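\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\bd}{\partial}
\newcommand{\cm}{\chi_-}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\PP}{\mathcal P}
\title{Embeddability in orientable 3-manifolds is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides, for two compact orientable $3$-manifolds $X$ and $M$, whether $X$ embeds in $M$. Consequently, embeddability of a $2$-dimensional simplicial complex in $M$ is decidable, with $M$ part of the input. The case $M=S^3$ is due to Matou\v{s}ek, Sedgwick, Tancer and Wagner. The main step shows that an embedded $X$ can be enlarged, in one of finitely many computable ways, to a submanifold with simpler boundary. Repeating it leads to a Dehn filling problem, which was solved by Schmalian.
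\end{abstract}

\section{Introduction}

\heading{The embedding problem.}
Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW} proved that it is decidable whether a $2$-complex embeds in $\mathbb R^3$, or equivalently in $S^3$. They proposed other ambient $3$-manifolds as a direction for further work. We settle the problem for all compact orientable ones. Embeddings are piecewise linear throughout.

\begin{theorem}\label{t:complex}
There is an algorithm that, given a finite $2$-dimensional simplicial complex $K$ and a triangulated compact orientable $3$-manifold $M$, decides whether $K$ embeds in $M$.
\end{theorem}

\heading{From complexes to manifolds.}
The manifolds that can occur as regular neighborhoods of $K$ form a finite computable list (\cite{Neu}; see \cite[Section 1]{MSTW}), and $K$ embeds in $M$ exactly when one of them does. So Theorem~\ref{t:complex} follows from the next statement.

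\begin{theorem}\label{t:manifold}
There is an algorithm that, given triangulated compact orientable $3$-manifolds $X$ and $M$, decides whether $X$ embeds in $M$.
\end{theorem}

Neither manifold has to be connected, irreducible or closed.

\heading{Related work.}
Belletti and Detcherry \cite[Question 1]{BD} state the problem of Theorem~\ref{t:manifold} in this generality, and they record two partial algorithmic answers. One is the algorithm of \cite{MSTW}. The other is Schmalian's algorithm \cite{Sch} deciding whether one manifold with toroidal boundary is a Dehn filling of another. We use the latter, which we cite from its arXiv version, as a black box. The problem is NP-hard already for $M=S^3$ \cite{MRST}.

Two earlier ideas are central to our proof. The first is the average length estimate of Jaco and Rubinstein, used in \cite{JS,MSTW}: a surface with many meridional boundary curves and little other topology has a short one. The second is Lackenby's use of singular surfaces and hyperbolic area to study handlebodies attached to an acylindrical manifold \cite{Lac}. We also rely on geometrization and on the virtual specialness theorems of Agol and Wise.

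\heading{What remains open.}
We give no useful bound on the running time. In particular, we do not decide whether the problem is in NP, even for $M=S^3$. Non-orientable $M$ are not covered.

\heading{The main technical contribution.}
Given an embedding of $X$ in a closed manifold, call two components of $\bd X$ \emph{adjacent} if they lie on the same complementary component. An embedding $e'$ \emph{dominates} $e$ if components adjacent under $e$ are also adjacent under $e'$.

\begin{theorem}\label{t:bound}
Given a compact oriented $X$ and a closed connected oriented $M$, one can compute a number $n$ with the following property. Every orientation-preserving embedding $X\to M$ is dominated by one that realizes a subdivision of $X$ as a subcomplex of a triangulation of $M$ with at most $n$ tetrahedra.
\end{theorem}

The oriented homeomorphism problem is decidable \cite{Kup}, so exhaustive search then gives Theorem~\ref{t:manifold} for closed connected $M$. For disconnected $M$ we try all distributions of the components of $X$. Section~\ref{s:boundary} treats $M$ with boundary.

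\section{An outline of the arguments}

The proof in \cite{MSTW} re-embeds $X$ so that its complement consists of handlebodies, and then finds an embedded planar surface in $X$ with meridional boundary. In a general $M$ neither step is available. We make three changes.

First, we ask for less than a short meridian. It is enough to find a meridian, or another piece of the complement, that is short \emph{up to Dehn twists}. The unknown twisting is removed by drilling out curves. This creates torus boundary components, and we leave those to the final Dehn filling problem.

Second, we use singular surfaces. We show that a singular surface in $M$ either yields such a meridian, or can be homotoped to cross a certain graph in $X$ only a few times. The difficulty lies in the $I$-bundles of $X$, where singular surfaces can be arbitrarily complicated. We drill out a link $L\subset X$ that contains the boundaries of these bundles, and we let the hyperbolic geometry of $M\setminus L$ choose the graph. This manifold is unknown to the algorithm, but only universal constants enter the estimates (Sections~\ref{s:pages} and~\ref{s:singular}).

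Third, we apply this alternative to surfaces coming from a cubulation of a geometric piece of $M$. If no meridian appears, the map induced by a component of $\bd X$ on fundamental groups belongs to a computable finite list. If this map has a kernel, a singular disk yields a meridian after all. If it is injective for every component, a whole complementary component can be added to $X$ (Section~\ref{s:proof}).

\section{The algorithm}\label{s:algo}

\heading{Conventions.}
Until Section~\ref{s:boundary}, $M$ is closed and connected. Manifolds are oriented, and embeddings and homeomorphisms of $3$-manifolds preserve orientation. This is no loss, since we can try all orientations of the components of $X$.

A surface, possibly one-sided, is \emph{incompressible} if it has no embedded compressing disk. It is \emph{essential} if it is two-sided, incompressible and boundary incompressible, and has no disk or sphere components. We write $\cm(P)$ for the sum of $\max(0,-\chi)$ over the components of $P$.

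Given an embedding $e$, we identify $X$ with its image and use the following notation:
\begin{itemize}
\item $Y$ is the closure of $M\setminus X$;
\item $V$ is the union of the solid torus components of $Y$, and $X^+=X\cup V$;
\item $F$ is the union of the components of $\bd X$ of genus at least $2$.
\end{itemize}
A \emph{meridian} is an essential simple closed curve in $\bd X$ that bounds a disk in $Y$.

An object associated with $e$ is \emph{bounded} if, up to the evident equivalence, it belongs to a finite list computable from $X$ and $M$ alone. The letter $C$ stands for constants computable from $X$ and $M$, and may change from line to line.

We use freely the algorithms for prime and JSJ decompositions and for finding hyperbolic structures \cite{Mat,Kup}, as well as the following standard facts.
\begin{itemize}
\item[(B1)] If $M$ is irreducible, a family of boundedly many disjoint incompressible tori is bounded up to homeomorphisms of $M$. (Each torus is a JSJ torus or is vertical in a Seifert piece.)
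\item[(B2)] In a bounded finite-volume hyperbolic manifold, a closed essential surface with bounded $\cm$ and no torus components is bounded up to isotopy \cite[Section 6.3]{Mat}.
\item[(B3)] A Seifert space with a horizontal surface $P$, where $\chi(P)<0$ and $\cm(P)$ is bounded, is bounded as a pair. (It is determined by a finite cyclic or dihedral action on a bounded surface.)
\end{itemize}

\begin{theorem}[Schmalian \cite{Sch}]\label{t:sch}
Given two compact oriented $3$-manifolds with toroidal or empty boundary, one can decide whether the second is a Dehn filling of the first.
\end{theorem}

It does not matter whether this is read with or without orientations. A connected sum with a chiral hyperbolic manifold of large volume turns the oriented question into an unoriented one.

\heading{Complexity.}
A \emph{full family} is a maximal family of disjoint, pairwise non-parallel incompressible tori in $M$. The \emph{complexity} of $e$ is $(\kappa,\varphi,\tau,\rho)$, ordered lexicographically, where
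\begin{itemize}
\item $\kappa=\cm(\bd X)$;
\item $\varphi=0$ if $M$ is irreducible and the interior of $X$ contains a full family, and $\varphi=1$ otherwise;
\item $\tau$ is the number of tori in $\bd X$;
\item $\rho$ is the total number of prime summands other than $S^3$ of $M$ and of the components of $X$.
\end{itemize}
We may always replace $e$ by $e\circ h$, where $h$ is a homeomorphism of $X$ preserving each boundary component. This changes neither the image nor adjacency.

We say that $e$ \emph{simplifies} if, after such a replacement, it extends to an embedding of a manifold $X'\supset X$, where the triangulated pair $(X',X)$ is bounded and one of the following holds: the extension has smaller complexity, or its complement is a possibly empty union of solid tori.

\begin{theorem}\label{t:simplify}
Suppose that $X$ is irreducible, has incompressible boundary, and has no ball or closed components, and that $Y$ is irreducible. Then $e$ simplifies.
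\end{theorem}

\begin{lemma}
Theorem~\ref{t:simplify} implies Theorem~\ref{t:bound}.
\end{lemma}

\begin{proof}
We compute a bound for each triple $(X,M,\varphi)$ recursively. Each call makes finitely many calls of smaller complexity, so the recursion terminates. If $X$ is empty or has a closed component, there is nothing to prove. Otherwise one of four cases applies.

\emph{Balls.} If $X$ has a ball component, delete it. In a dominating embedding of the rest, put the ball back next to a boundary component to which it was adjacent, if there was one.

\emph{Spheres.} Suppose that a sphere in $X$ bounds no ball in $X$, or that a sphere in $Y$ bounds no ball in $Y$. Cut $M$ along it and cap off with two balls, which we add to $X$ in the first case. This gives one or two bounded instances. In each, $\rho$ is smaller, and $\kappa$ and $\tau$ are not larger. Nor is $\varphi$, since in an irreducible $M$ a full family can be isotoped off the sphere within $X$.

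Take bounded dominating embeddings of the new instances and undo the cut. In the first case we remove the capping balls and glue. In the second we remove balls from complementary components that touch the same components of $\bd X$ as before. The resulting closed manifold is $M$, and adjacency is preserved.

\emph{Disks.} If $X$ is irreducible and $\bd X$ has a compressing disk in $X$, compute one and cut $X$ along it. This lowers $\kappa$, or it turns a solid torus into a ball and lowers $\tau$. The two scars lie on equal or adjacent boundary components. In a bounded dominating embedding we can therefore join them by a bounded $1$-handle. Doing so disconnects no complementary component.

\emph{Simplification.} In the remaining case Theorem~\ref{t:simplify} gives $X'$. If the complexity drops, take a bounded embedding of $X'$ dominating the given one. Its restriction to $X$ dominates $e$. If the complement of $X'$ consists of solid tori, then no two components of $\bd X'$ are adjacent, so any Dehn filling of $X'$ homeomorphic to $M$ will do. Theorem~\ref{t:sch} tells us which manifolds in the list have such a filling, and we find one for each by search.
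\end{proof}

From now until the end of Section~\ref{s:proof} we assume the hypotheses of Theorem~\ref{t:simplify}. Since $Y$ is irreducible, the tori of $\bd X^+$ are incompressible in $Y$.

Several lemmas will say that $e$ simplifies unless some property holds. Some of them involve a parameter, on which the list of manifolds $X'$ then depends. The parameter values that we use are computed from $X$ and $M$, never from these lists.

\heading{Absorbing twists.}
A curve, graph or gluing map on $\bd X$ is \emph{twist-bounded} if it becomes bounded after applying boundedly many powers of Dehn twists about bounded curves. The exponents are arbitrary.

\begin{lemma}\label{l:drill}
Let $A\subset Y$ be a submanifold meeting $X$ in a subsurface of $\bd X$. Suppose that $A$ has a bounded triangulation for which the attaching map is twist-bounded. Then, up to isotopy, there is a bounded pair $(X',X)$ with $X'$ obtained from $X\cup A$ by drilling out curves. In particular, $e$ simplifies if there is a twist-bounded meridian in $F$.
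\end{lemma}

\begin{proof}
Insert a collar $\bd X\times I$ between $X$ and $A$, and place the twisting curves at successive levels. Drill out a neighborhood of each curve. A twist at that level now extends over the drilled collar, as a twist along an annulus ending on the new torus. So the exponents do not affect the pair $(X',X)$. For the last claim let $A$ be a $2$-handle. Attaching it lowers $\kappa$, and drilling does not change $\kappa$.
\end{proof}

\section{Straightening surfaces in $X$}

\heading{Pieces.}
Cut $X$ along its characteristic tori and annuli, which come from the JSJ decomposition of the double of $X$ along $F$ \cite{Joh,Bon}. The pieces are of three kinds.
\begin{itemize}
\item \emph{Hyperbolic pieces} have finite volume, totally geodesic boundary along $F$, and cusps at their tori and annuli.
\item \emph{Pages} are $I$-bundles over surfaces with $\chi<0$, with horizontal boundary in $F$.
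\item \emph{Seifert pieces} meet $F$ in fibered annuli. With these annuli regarded as mirrors, the base orbifold is hyperbolic, except in the \emph{flat} pieces. These are components $T^2\times I$ of $X$ and twisted $I$-bundles over a Klein bottle or a M\"obius band.
\end{itemize}
Fibers do not match across a cutting torus. Every cutting annulus borders a hyperbolic piece or a non-flat Seifert piece.

A graph is \emph{admissible} if each component lies in the interior of a hyperbolic piece or is a regular fiber of a non-flat Seifert piece. In this section $X_1$ is obtained from $X$ by cutting along some characteristic or vertical tori and discarding components. It inherits a decomposition into pieces.

\begin{lemma}\label{l:straight}
Let $\Theta\subset X_1$ be a bounded admissible graph. Every map $(P,\bd P)\to(X_1,\bd X_1)$ of a compact orientable surface is homotopic, as a map of pairs, to one that meets $\Theta$ in at most $C\cm(P)$ points.
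\end{lemma}

\begin{proof}
Homotope the map so that the preimage of the cutting surfaces has as few components as possible, and cut $P$ along it. To a part $P'$ with $a$ cutting arcs in its boundary assign the index $\chi(P')-a/2$. The indices add up to $\chi(P)$.

A part of positive index is a sphere, or a disk with $a\le1$. The manifold $X_1$ is aspherical, its boundary is incompressible, and the cutting surfaces are essential. So such a part could be removed by a homotopy, unless it is a whole component of $P$, and then it can be moved off $\Theta$. We may thus assume that all indices are nonpositive and add up to $-\cm(P)$.

Consider a part in a hyperbolic piece. If its index is $0$, it is a torus, an annulus or a rectangle. It can then be homotoped into the boundary and the cusps, or into a neighborhood of a graph, and so off $\Theta$.

Otherwise triangulate the part, with vertices at the corners and one vertex on each remaining boundary curve (or a single vertex if it is closed). The number of triangles is at most a universal multiple of the absolute value of the index. Straighten the triangles. The cusp neighborhoods and the geodesic boundary are convex, so boundary edges stay in them, and the homotopy extends over the rest of $P$ away from $\Theta$. Each straight triangle has area less than $\pi$. Averaging over small isotopies of $\Theta$, as in Crofton's formula, gives a position in which the number of intersections is at most $C$ times the area.

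In a non-flat Seifert piece, apply the same argument to the projection to the base, which we equip with geodesic mirrors and cusps. The homotopy lifts to the piece. The area of the base has a universal lower bound. So some regular fiber outside the cusps is met at most a universal constant times the area of the projected parts. Isotope the fibers of $\Theta$ next to it.
\end{proof}

For an element $g$ acting on a tree $T$, let $\|g\|_T$ be its translation length.

\begin{lemma}\label{l:tree}
Let $N$ be a compact $3$-manifold, and let $\widetilde N\to T$ be an equivariant map to a tree on which $\pi_1N$ acts without inversions. Let $\Sigma\subset N$ be the surface covered by the preimage of the edge midpoints. If $\sigma\colon\Sigma\to N$ is homotopic to the inclusion as a map of pairs, then every loop $g$ in the interior of $N$, transverse to $\sigma$, meets it at least $\|g\|_T$ times.
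\end{lemma}

\begin{proof}
Assume $\|g\|_T>0$ and lift $g$ to a line. For each edge of the axis, the line has odd intersection number with the preimage of the midpoint, and its ends leave every bounded neighborhood of that preimage. The lifted homotopy moves points a bounded distance, so it preserves this intersection number. The axis has $\|g\|_T$ edges per period.
\end{proof}

\begin{corollary}\label{c:boundary}
Let $\theta\subset\bd X_1$ be a closed curve isotopic to a bounded admissible curve. If $P\subset X_1$ is essential, then the geometric intersection number of $\theta$ and $\bd P$ is at most $C\cm(P)$.
\end{corollary}

\begin{proof}
Put $\theta$ and $\bd P$ in minimal position. Since $P$ is boundary incompressible, a lift of $\theta$ crosses each lift of $P$ at most once. So the intersection number is the translation length of $\theta$ on the tree dual to $P$. Apply Lemmas~\ref{l:straight} and~\ref{l:tree}.
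\end{proof}

\heading{The link $L$ and the surface $R$.}
Let $X_0$ be the union of the pieces that are not pages, and let $S$ be the union of the middle surfaces of the pages. Let $L\subset\bd X_0$ consist of $\bd S$, the boundary curves of the cutting annuli that border no page, and curves cutting the geodesic boundary of the hyperbolic pieces into pairs of pants.

Take $S\cup\bd X_0$, discard the tori of $\bd X$, and cut along $L$. Call the resulting surface $R$. Its components are the components of $S$, pairs of pants, and annuli.

We push $X_0\cup S$ into the interior of $X$, so that $X$ is its regular neighborhood. There is a projection $\pi\colon F\to R\cup L$, which is two-to-one over $S$ and one-to-one over the rest of $R$. The link $L$ is isotopic to an admissible link, and each of its components is homotopic to an essential curve in $F$.

\begin{lemma}\label{l:marking}
Let $\Lambda\subset R$ be a graph with boundedly many edges. After composing $e$ with a homeomorphism supported in the pages, $\pi^{-1}(\Lambda\cup L)$ is twist-bounded. If a subgraph of it cuts $F$ into disks and annuli, then every simple closed curve crossing that subgraph boundedly often is twist-bounded as well.
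\end{lemma}

\begin{proof}
A surface contains finitely many such graphs, up to isotopy and up to homeomorphisms that fix the boundary pointwise. On $S$ these homeomorphisms extend over the pages and then, by the identity, over $X$. (For a closed page we use the finite-index subgroup that preserves the boundary components.) On pants and annuli they are products of twists about curves of $L$. A curve as in the last sentence is bounded relative to the subgraph, up to twists about the cores of the complementary annuli.
\end{proof}

\section{Embedded meridional surfaces}

Let $Z$ be the union of the pieces that meet $F$. On each torus of $\bd Z$ fix a \emph{pattern}: two curves meeting once if the torus bounds a hyperbolic piece of $Z$, and one fiber if it bounds a Seifert piece of $Z$.

\begin{lemma}\label{l:embedded}
Fix a number $k$. Let $P$ be an essential surface in $X$, or an essential surface in $\overline{X\setminus Z}$ that meets $Z$ in one curve crossing the pattern at most $k$ times. Suppose that $b\ge1$ components of $\bd P$ are meridians and that $\cm(P)\le kb$. Then $e$ simplifies.
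\end{lemma}

\begin{proof}
In this proof constants may depend on $k$. Isotope $P$ to meet the cutting surfaces minimally. Some component of $\bd X$ contains $m\ge b/C$ of the meridians.

Suppose it is a component of $F$. By Corollary~\ref{c:boundary}, $\bd P$ crosses $\pi^{-1}(L)$ at most $Cb$ times, so one meridian $\gamma$ crosses it boundedly often. In the pages, $P$ is vertical or horizontal \cite[Section 5]{Joh}. Hence the parts of $\gamma$ on the two sides of the pages project to \emph{disjoint} simple arcs, or to a simple closed curve, in $S$. By Lemma~\ref{l:marking}, $\gamma$ is twist-bounded, and Lemma~\ref{l:drill} applies.

Suppose it is a torus $T$, lying in a piece $\Sigma$. Then $T$ bounds a component of $V$. We show that its meridian $\mu$ is bounded after a homeomorphism of $X$. Adding this solid torus to $X$ then lowers $\tau$ without raising $\kappa$ or $\varphi$.

If $\Sigma$ is hyperbolic, apply Corollary~\ref{c:boundary} to two curves generating $H_1(T)$. If $\Sigma=T^2\times I$, all slopes are equivalent under homeomorphisms. If $\Sigma$ is the twisted $I$-bundle over the Klein bottle, essential surfaces have only two boundary slopes.

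Otherwise $\Sigma$ is a non-flat Seifert piece. By Corollary~\ref{c:boundary}, $\mu$ meets the fiber boundedly often, and we may assume that it is not the fiber. If $\Sigma$ meets another component of $\bd X$, twists along a vertical annulus from $T$ to that component make $\mu$ bounded.

If it does not, then $P\cap\Sigma$ is horizontal, of degree $d\le Cb$, and all other boundary tori $T'$ of $\Sigma$ are cutting tori. We claim that $P\cap T'$ has length at most $Cb$. It crosses the fiber of $\Sigma$ exactly $d$ times. It also crosses a second fixed slope at most $Cb$ times:
\begin{itemize}
\item by Corollary~\ref{c:boundary} in the neighboring piece, if that piece is hyperbolic or non-flat;
\item by hypothesis, if $P$ ends on $Z$ along $T'$;
\item trivially, if the neighbor is flat, since then the slope of $P\cap T'$ is one of two fixed slopes, neither of them the fiber of $\Sigma$.
\end{itemize}
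This proves the claim. The boundary slopes of a horizontal surface, measured against a fixed section, have a sum that depends only on $\Sigma$. Hence $P\cap T$ also has length at most $Cb$. It consists of $m$ copies of $\mu$, so $\mu$ is bounded.
\end{proof}

\begin{lemma}\label{l:stable}
Fix a number $\lambda$. Unless $e$ simplifies, the following hold.
\begin{enumerate}
\item[\rm(i)] $X^+$ is irreducible and has incompressible boundary.
\item[\rm(ii)] If a torus of $\bd Z$ bounds a solid torus in $X^+$, then the meridian of this solid torus crosses the pattern more than $\lambda$ times.
\item[\rm(iii)] $M$ is irreducible and $\varphi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (ii) fails for a component of $V$, its meridian is bounded after twisting along a vertical annulus to $F$, and we fill it as above. For any other failure of (i) or (ii), take an offending sphere or disk that meets $V$ in the least number $b$ of meridian disks. Then $b\ge1$. The part $P$ in $X$ is essential, since a compression or boundary compression would lower $b$. It satisfies $\cm(P)\le b$. In case (ii) it lies in $\overline{X\setminus Z}$, because the solid torus contains no part of $F$. So Lemma~\ref{l:embedded} applies.

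For (iii), let $\T$ be an essential sphere if $M$ is reducible, and a computed full family otherwise. Put $P=\T\cap X$. Minimize $\cm(P)$ and then the number of curves in $\T\cap\bd X$, over all essential spheres or over the isotopy class of the family. A compression, a boundary compression, or the removal of a disk component would lower this pair. So $P$ is essential or empty.

In particular, the disk components of $\T\cap Y$ are bounded by meridians. Their number $b$ satisfies $b\ge\chi(\T)+\cm(P)$. A sphere must meet $\bd X$, because $X$ and $Y$ are irreducible. So Lemma~\ref{l:embedded} applies, unless $\T$ is a full family, $b=0$, and $\bd X$ cuts $\T$ into annuli and tori.

In that case, cut $\bd X$ along $\T$. Boundedly many of the resulting components are not annuli. The annuli are incompressible in $M$ cut along $\T$, and by minimality none is parallel into $\T$. By Kneser--Haken finiteness they fall into boundedly many parallel classes. Hence all but boundedly many annuli of $\T\cap Y$ have product regions of $Y$ on both sides, and the annuli of $\T\cap Y$ form boundedly many parallel families.

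Let $X'$ be the union of $X$ with a neighborhood of one annulus from each family and of the tori of $\T$ that lie in $Y$. Then $X'$ contains a copy of $\T$, and $\kappa$ has not increased. The attaching curves are boundary curves of disjoint essential annuli in $X$. Such annuli can be made vertical in pages and Seifert pieces, or parallel to cutting annuli, so the curves are bounded after a homeomorphism of $X$. Thus $e$ simplifies if $\varphi=1$.
\end{proof}

\begin{proposition}\label{p:tori}
If $F=\emptyset$, then $e$ simplifies.
\end{proposition}

\begin{proof}
We may assume the conclusions of Lemma~\ref{l:stable}. Put $Y'=Y\setminus V$. The tori of $\bd Y'$ are incompressible on both sides, hence in $M$. By (B1), the pair $(M,X^+)$ is bounded up to homeomorphism, and we fix bounded triangulations of $X^+$ and $Y'$.

Let $T$ be a component of $\bd Y'$. The map $H_1(T;\mathbb Q)\to H_1(X^+;\mathbb Q)$ is nonzero. So $X^+$ contains an essential surface with bounded $\cm$ that meets $T$ in a slope $s$, bounded in the triangulation of $X^+$. Isotope this surface to meet $V$ minimally. By Lemma~\ref{l:embedded}, we may assume that it lies in $X$.

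If the piece of $X$ at $T$ is not flat, Corollary~\ref{c:boundary} shows that $s$ has bounded intersection number with a bounded slope of $X$. If the piece is a twisted $I$-bundle over the Klein bottle, $s$ is one of two fixed slopes. In both cases the gluing of $Y'$ to $X$ along $T$ is twist-bounded. A component $T^2\times I$ of $X$ is also a component of $X^+$, and we reparametrize it so that both of its gluings are bounded.

Lemma~\ref{l:drill} with $A=Y'$ now gives a bounded $X'$ whose complement consists of solid tori.
\end{proof}

\section{A graph in the pages}\label{s:pages}

From now on $F\ne\emptyset$ and the conclusions of Lemma~\ref{l:stable} hold. We take $\lambda=2C_0$, where $C_0$ is the constant of Lemma~\ref{l:straight} for $L$ together with a copy of the pattern pushed into $Z$.

Let $\T\subset X$ be a full family, isotoped so that each torus is a cutting torus, is vertical, or is parallel to a boundary torus. Let $N$ be a component of $M$ cut along $\T$ that contains part of $F$. By (B1), $N$ is bounded. Every incompressible torus in $N$ is boundary parallel, so $N$ is hyperbolic or Seifert fibered.

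We now write $X^+,Y,F,L,R$ for their parts in $N$, and $Z$ for the union of the pieces of $X\cap N$ that meet $F$. Let $X_0^+$ be $X_0$ together with the solid tori of $V$. Let $Q$ be the exterior of $L$ in $N$, so that $R$ is properly embedded in $Q$. Note that $Q$ need not be bounded.

\begin{lemma}\label{l:incompressible}
Unless $e$ simplifies, $R$ and the tori of $\bd X^+$ are incompressible in $Q$, and $Q$ is irreducible.
\end{lemma}

\begin{proof}
The tori are incompressible in $X^+$ and in $Y$. So a compressing disk for $R$ can be taken to lie in $X_0^+$ or on the side of $Y$. In the first case its boundary is an essential curve in a pair of pants or an annulus, hence parallel to a component of $L$. This contradicts Lemma~\ref{l:stable}(i). In the second case its boundary lifts to a meridian in $F$, which is twist-bounded by Lemma~\ref{l:marking}.

The other claims follow by innermost disk arguments, since $X_0^+$ and $Y$ are irreducible.
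\end{proof}

\heading{The thick part.}
Choose a family $\J$ of incompressible tori cutting $Q$ into hyperbolic and Seifert pieces. We include in $\J$ the tori of $\bd X^+$ that lie in the interior of $Q$. We also include a parallel copy of $\bd Q$, unless $Q$ is a solid torus.

From each hyperbolic piece remove standard cusp neighborhoods and Margulis tubes of radius at least $1$ about the geodesics shorter than a small universal constant. What remains is the \emph{thick part}. It has uniformly bounded geometry, so it has a triangulation whose simplices are uniformly bi-Lipschitz to a regular one \cite{Bow}. All constants here are universal.

Let $U$ be the closure of the complement of the thick part in $Q$. The \emph{weight} of a surface is its number of intersections with the edges of the triangulation. By Crofton's formula, an isotopy supported near the edges makes the weight at most a universal multiple of the area near the thick part.

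\begin{lemma}\label{l:weight}
The surface $R$ can be isotoped so that it has bounded weight and meets triangles in arcs and tetrahedra in disks. Moreover, $R\cap U$ can be made incompressible in $U$, with boundary essential in $\bd U$.
\end{lemma}

\begin{proof}
Isotope $R$ to meet $\J$ minimally, keeping it disjoint from the tori of $\bd X^+$. In a hyperbolic piece $H$, the surface $R\cap H$ is incompressible and has no disks or boundary parallel annuli. Modify the metric deep in the cusps, keeping the curvature nonpositive, so that $H$ becomes compact with flat totally geodesic boundary. Make $\bd(R\cap H)$ geodesic.

We use the existence theorem for least area surfaces in an isotopy class (\cite{MSY}, \cite[Sections 5 and 6]{HS}). It says that an incompressible surface, one-sided or not, in an irreducible manifold with convex boundary is isotopic rel boundary to a minimal surface. Closed components may appear with multiplicity, and then we take nearby parallel copies. By the Gauss equation and the Gauss--Bonnet formula, the area in the unmodified region is at most $2\pi\cm(R)$, up to an arbitrarily small error. So we may assume that the weight is bounded.

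Next use incompressibility to remove circles in triangles, and to compress the parts of $R$ in tetrahedra and in $U$. Each step replaces a disk of $R$ by a disk of weight zero. Finally, remove the circles of $R\cap\bd U$ that are trivial in $\bd U$. There are boundedly many, each of bounded length, and each bounds a bounded disk in $\bd U$. So the weight stays bounded, and we can repeat the previous step.
\end{proof}

\begin{lemma}\label{l:graphpart}
Unless $e$ simplifies, every component of $R\cap U$ is an annulus, a M\"obius band, or a meridian disk of a tube.
\end{lemma}

\begin{proof}
The manifold $U$ is a union of Seifert spaces, namely the Seifert pieces of $Q$, the tubes and the cusp collars. If the claim fails, one of them, $\Sigma$, meets $R$ in a surface having a component with $\chi<0$.

No curve of $R\cap\bd\Sigma$ bounds a disk in $R$. Indeed, if $\Sigma$ is a tube, these curves are not meridians of it, since $R\cap\Sigma$ is incompressible. Hence they are nontrivial in $Q$. In the other cases $\bd\Sigma$ is incompressible in $Q$, or $\Sigma=Q$.

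A \emph{layer} is a product $T^2\times I$ meeting $R$ in a twice-punctured projective plane, with one boundary curve on each side. An incompressible surface with $\chi<0$ in $T^2\times I$ is a stack of layers. In a solid torus it is a stack of layers closed off by a meridian disk \cite{BW,Fro,Ran}.

Remove from $\Sigma$ a collar of $\bd\Sigma$ and fibered neighborhoods of the exceptional fibers and of three regular fibers. This leaves a circle bundle $\Sigma^\circ$. Isotope $R$ within $\Sigma$ to minimize $\cm(R\cap\Sigma^\circ)$ and then the number of curves in $R\cap\bd\Sigma^\circ$. Then $R\cap\Sigma^\circ$ is incompressible and boundary incompressible, hence horizontal or vertical.

Cut $R\cap\Sigma$ along the boundaries of $\Sigma^\circ$ and of the layers, but only along curves that bound no disk in $R$. Some part has $\chi<0$. There are two possibilities.
\begin{itemize}
\item The part is the intersection of $R$ with a layer. Call this layer $U_0$.
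\item The part is a horizontal component of $R\cap\Sigma^\circ$ with meridian disks attached. Let $U_0$ be the union of $\Sigma^\circ$ with the solid tori that meet $R$ in meridian disks.
\end{itemize}
In both cases $\chi(R\cap U_0)<0$, and no boundary curve of $R\cap U_0$ bounds a disk in $R$. The pair $(U_0,R\cap U_0)$ is bounded, by (B3) in the second case.

The manifold $A=Y\cap U_0$ is a union of components of $U_0$ cut along $R$, so it is bounded. By Lemma~\ref{l:marking} its attaching map is twist-bounded. Adding $A$ to $X$ replaces an essential subsurface of $F$ with $\chi<0$ by annuli and tori, which lowers $\kappa$. Apply Lemma~\ref{l:drill}.
\end{proof}

The triangulation divides the thick part of $R$ into boundedly many disks. Let $\Lambda$ be the $1$-skeleton of this cell structure, and put $\Lambda_F=\pi^{-1}(\Lambda)$. By Lemma~\ref{l:graphpart}, $\Lambda_F$ cuts $F$ into disks and annuli. Those that do not lie over the thick part will be called \emph{thin}.

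A path in $F$ has \emph{size} at most $k$ if it is a concatenation of at most $k$ paths, each an edge of $\Lambda_F$ or an arbitrary path in a thin disk or annulus.

\begin{lemma}\label{l:Qstraight}
Every map $(P,\bd P)\to(Q,\bd Q)$ of a compact orientable surface is homotopic to one of weight at most $C\cm(P)$, and to one meeting $\Lambda$ at most $C\cm(P)$ times. If instead one boundary component is a fixed loop $c$ of size at most $k$, pushed into $Y$, the second bound becomes $C(\cm(P)+k)$.
\end{lemma}

\begin{proof}
Remove the disks cut off by the preimage of $\J$, and straighten the parts in hyperbolic pieces as in Lemma~\ref{l:straight}. The resulting area is at most a universal multiple of $\cm(P)$, and this gives the bound on the weight.

Slide each edge of $\Lambda$ across its triangle. This ambient isotopy moves $\Lambda$ into a thin neighborhood of the $1$-skeleton, where it runs along each edge boundedly often. The second bound follows.

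Now consider $c$, after this isotopy. Its paths in $U$ can be homotoped within $U$ to meet the hyperbolic pieces in at most two geodesic segments each, because tubes and cusps are convex. The rest of $c$ lies in boundedly many tetrahedra, in which $R$ has bounded combinatorial type. So a homotopy crossing $\Lambda$ at most $Ck$ times turns $c$ into a loop $c'$ that keeps a definite distance from the $1$-skeleton and consists, in the hyperbolic pieces, of at most $Ck$ geodesic segments. Straighten rel $c'$, using at most $C(\cm(P)+k)$ triangles. The final perturbation near the edges does not move $c'$.
\end{proof}

\section{Singular meridional surfaces}\label{s:singular}

\begin{lemma}\label{l:link}
Every map $(P,\bd P)\to(X^+,\bd X^+)$ of a compact orientable surface is homotopic, as a map of pairs, to one meeting $L$ at most $2C_0\cm(P)$ times.
\end{lemma}

\begin{proof}
Let $z$ be the minimum of $\cm$ of the preimage of $Z$, over all maps in the homotopy class. Shrink $Z$ to $Z'$ by pushing its tori inward, so that the pushed-in pattern lies on $\bd Z'$ and $L\subset Z'$. By Lemma~\ref{l:straight}, we may assume that $P$ meets $L$ and this pattern at most $C_0z$ times in total.

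Cut $P$ along the preimage of the tori of $\bd Z'$. Remove by a homotopy each disk part whose boundary is null-homotopic in its torus. This adds no intersections with $L$ or the pattern. No disk parts bounded by these curves remain in $Z'$. Let $b$ be the number of such disk parts outside $Z'$.

Each of these disks shows that a torus of $\bd Z'$ is compressible on the outside. Since $X^+$ is irreducible and the inner side reaches $F$, that torus bounds a solid torus in $X^+$. This solid torus contains no piece meeting the boundary of $X^+$, so Lemma~\ref{l:stable}(ii) applies to it. Hence the boundary of the disk crosses the pattern more than $\lambda$ times, and $b\le C_0z/\lambda=z/2$.

Additivity of the Euler characteristic gives $z\le\cm(P)+b$. Therefore $z\le2\cm(P)$.
\end{proof}

We need the following form of the loop theorem, which comes from its cut-and-paste proof (see \cite[Section 3.3]{Mat}). If a loop is essential in $\bd Y$, is null-homotopic in $Y$, and crosses a graph in $\bd Y$ at most $n$ times, then some meridian crosses that graph at most $2n$ times. By Lemmas~\ref{l:marking} and~\ref{l:drill}, we conclude:
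\begin{itemize}
\item[$(*)$] $e$ simplifies if an essential loop in $F$ is null-homotopic in $Y$ and crosses $\Lambda_F$ boundedly often.
\end{itemize}

\begin{proposition}\label{p:singular}
Fix a number $k$. Unless $e$ simplifies, the following hold.
\begin{enumerate}
\item[\rm(i)] Every map $\sigma\colon(\Sigma,\bd\Sigma)\to(N,\bd N)$ of a compact connected orientable surface is homotopic, as a map of pairs, to one of weight at most $C\cm(\Sigma)$. Here $C$ does not depend on $k$.
\item[\rm(ii)] No essential loop in $F$ of size at most $k$ is null-homotopic in $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i) we may assume $\chi(\Sigma)\le0$, since spheres and disks can be homotoped to a point or into $\bd N$. If (ii) fails, let $\sigma\colon\Sigma\to N$ be a singular disk bounded by the offending loop $c$, pushed into $Y$. We keep $c$ fixed. Put $k'=0$ in the first case and $k'=k$ in the second.

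Let $x$ be the minimum of $\cm(\sigma^{-1}(X^+))$ over the homotopy class. By Lemma~\ref{l:link}, we may homotope $\sigma$ to meet $L$ at most $Cx$ times. Its part in $Q$ then has $\cm\le\cm(\Sigma)+Cx$. By Lemma~\ref{l:Qstraight}, a further homotopy makes it meet $\Lambda$ at most
\[
w=C\bigl(x+\cm(\Sigma)+k'\bigr)
\]
times. In case (i) the same lemma also gives a homotopic map of weight at most $w$.

Make $\sigma$ transverse to $R$, and take $X^+$ to be a very thin neighborhood of $X_0^+\cup S$. The curves $\sigma^{-1}(F)$ then cross $\Lambda_F$ at most $2w$ times.

Cut $\Sigma$ along the preimage of $\bd X^+$. Whenever a part is a disk whose boundary is a cutting curve null-homotopic in $\bd X^+$, remove that curve by a homotopy. This is possible because $\pi_2N=0$, and it does not change the other curves. Afterwards no part in $X^+$ is a disk, by Lemma~\ref{l:stable}(i). So the parts in $X^+$ have total Euler characteristic at most $-x$. Hence the number $b$ of disk parts in $Y$ satisfies
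\[
b\ge x+\chi(\Sigma).
\]
The boundary of each such disk is an essential loop in $F$, since the tori of $\bd X^+$ are incompressible in $Y$. The only exception is a disk that is all of $\Sigma$. In that case $c$ is null-homotopic in $Y$, and $(*)$ applies to $c$.

In case (i), suppose $x>2\cm(\Sigma)$. Then $b\ge x/2>0$ and $w\le Cx$. So the boundary of one of the disks crosses $\Lambda_F$ at most $2w/b\le C$ times, and $e$ simplifies by $(*)$. Otherwise $w\le C\cm(\Sigma)$, as claimed.

In case (ii) we have $b\ge x+1$ and $w\le C(x+k)$. Again $2w/b$ is bounded, and $e$ simplifies.
\end{proof}

\section{Proof of the simplification theorem}\label{s:proof}

We continue with the assumptions of Section~\ref{s:pages}, and we assume the conclusions of Proposition~\ref{p:singular}. Put $G=\pi_1N$.

Cut $F$ along the thin annuli, and call the resulting surfaces \emph{blocks}. The core of a thin annulus is essential in $F$. Otherwise it would be null-homotopic in $Q$, so the annulus would lie over a tube and have meridional boundary, contrary to the incompressibility of $R\cap U$. Thus blocks have $\chi\le0$, and every component of $F$ contains a block with $\chi<0$.

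The fundamental group of a block is generated by loops of bounded size. So Proposition~\ref{p:singular}(ii) gives three facts.
\begin{itemize}
\item[(a)] The core of every thin annulus is nontrivial in $G$.
\item[(b)] A block with $\chi<0$ has non-abelian image in $G$.
\item[(c)] $N$ is hyperbolic, or is Seifert fibered over a hyperbolic orbifold. Indeed, otherwise $G$ has a normal subgroup of bounded index $n$ that is nilpotent of class at most $2$. Then $[[u^n,v^n],u^n]$ is trivial in $G$, for non-commuting loops $u,v$ of bounded size in a block.
\end{itemize}
Let $\Gamma$ be $G$ if $N$ is hyperbolic, and the orbifold group of the base otherwise. It is a lattice acting on $\mathbb H^3$ or $\mathbb H^2$.

\begin{lemma}\label{l:spine}
There is a twist-bounded graph $\Lambda_0\subset F$ that cuts $F$ into disks and has boundedly many edges, each of bounded size. It is homotopic in $N$ to a map into the $1$-skeleton of the thick part that runs over each edge boundedly often.
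\end{lemma}

\begin{proof}
Let $H$ be the component of the thick part that carries some block with $\chi<0$. Each torus $T$ of $\bd H$ is compressible or boundary parallel in $N$. So one side of $T$ is a solid torus, is a collar of a torus of $\bd N$, or lies in a ball. This \emph{small side} has abelian image in $G$, so by (b) it does not contain $H$. Thus $N$ is the union of $H$ and the small sides.

By (b) again, the blocks in the small sides are annuli. So the part of $F$ outside $H$ consists of meridian disks of tubes and of annuli $A$. By (a), each $A$ is an incompressible annulus in a solid torus or a collar. Hence it is parallel to an annulus $A'\subset\bd H$.

The curves $\bd A'$ have bounded length in the triangulation of $\bd H$. Choose a spanning arc of $A'$ that visits at most once each region into which $\bd A'$ cuts a triangle. This arc may be long, but it is homotopic to an edge path that uses each edge boundedly often. Let $\alpha_A$ be the corresponding spanning arc of $A$. We can put all of its twisting into one thin annulus, so it has bounded size.

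Let $\Lambda_0$ be the union of the arcs $\alpha_A$ and the part of $\Lambda_F$ over $H$. It is twist-bounded by Lemma~\ref{l:marking}.
\end{proof}

For a component $F_0$ of $F$, we use the graph $\Lambda_0$ to present $\pi_1F_0$. Let $\psi\colon\pi_1F_0\to\Gamma$ be the induced homomorphism.

\begin{lemma}\label{l:hom}
The homomorphism $\psi$ is bounded up to conjugacy.
\end{lemma}

\begin{proof}
The group $\Gamma$ has a normal subgroup $\Gamma'$ of finite index $n$ that is the fundamental group of a compact special cube complex $\mathcal K$. This is due to Agol \cite{Agol} for closed hyperbolic $N$ and to Wise \cite{Wise} for cusped $N$, and it is elementary for $2$-orbifolds. We find $\Gamma'$ and $\mathcal K$ by enumeration.

Each hyperplane of $\mathcal K$ gives an action of $\Gamma'$ on a tree $T_i$. An element $g\in\Gamma'$ has a combinatorial axis \cite{Hag}, so it is conjugate to an edge loop of length $\sum_i\|g\|_{T_i}$.

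Let $N'\to N$ be the cover corresponding to $\Gamma'$. Compute a map $N'\to\mathcal K$ inducing the quotient map to $\Gamma'$, and let $\Sigma_i\subset N'$ be the preimages of the hyperplanes. These surfaces are bounded. Project their components to $N$, and homotope them to have bounded weight, using Proposition~\ref{p:singular}(i). The homotopies lift to $N'$.

Let $g$ be a loop of bounded length in $\Lambda_0$. By Lemma~\ref{l:spine}, it is homotopic to a loop that meets the homotoped surfaces boundedly often. Lemma~\ref{l:tree}, applied in $N'$, bounds $\|\psi(g)^n\|_{T_i}$ for every $i$. So $\psi(g)^n$ is conjugate to a bounded element, and the hyperbolic translation length of $\psi(g)$ is bounded.

Apply this to a symmetric generating set of $\pi_1F_0$ and to the products of two generators. By \cite[Theorem 1.4]{BF}, a finite set of isometries of a Gromov hyperbolic space moves some point by at most the largest translation length of its elements and their pairwise products, plus a constant. So all generators move some point a bounded distance.

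If this point lay more than a bounded distance inside a cusp, the image of $\psi$ would lie in a cusp subgroup. Then $F_0$ would have abelian image in $G$, contrary to (b). So the point is at bounded distance from the orbit of a base point, and a conjugate of $\psi$ sends the generators to bounded elements.
\end{proof}

\heading{The non-injective case.}
A finitely generated subgroup of a hyperbolic $3$-manifold group is either a virtual fiber or geometrically finite, and in the second case it is a virtual retract. This combines tameness, the covering theorem, and \cite{Agol,Wise}; see \cite{AFW}. A closed surface subgroup of a $2$-orbifold group has finite index.

So if $\psi$ is injective, there are finite-index subgroups $B<\pi_1F_0$ and $\Gamma_1<\Gamma$ such that one of the following holds:
\begin{itemize}
\item $\psi|_B$ has a left inverse $r\colon\Gamma_1\to B$;
\item $\psi|_B$ is the inclusion of $B$ in a decomposition $\Gamma_1=B\rtimes\mathbb Z$.
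\end{itemize}
Either property can be found by enumeration, and it certifies injectivity because $\pi_1F_0$ is torsion-free. For each homomorphism in the list of Lemma~\ref{l:hom}, we search in parallel for such a certificate and for a nontrivial element of the kernel. One of the searches ends.

Hence a non-injective $\psi$ kills a bounded element $u\ne1$. If $N$ is hyperbolic, $u$ is trivial in $G$. If $N$ is Seifert fibered, $u$ is a power of the fiber in $G$, and its commutator with a suitable bounded conjugate is nontrivial in $\pi_1F_0$ and trivial in $G$. In both cases an essential loop of bounded size is null-homotopic in $N$, and $e$ simplifies by Proposition~\ref{p:singular}(ii).

\heading{The injective case.}
Suppose that $\psi$ is injective for every component of $F$. Then all of $\bd X^+$ is incompressible on both sides, and so in $N$.

First assume that some component $F_0$ is a virtual fiber. This is always so if $N$ is Seifert fibered, since $F_0$ is then horizontal. As $F_0$ is closed and embedded, it cuts $N=M$ into $I$-bundles. All components of $\bd X^+$ are parallel to $F_0$, so $X^+$ is a union of $I$-bundles over closed surfaces.

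By Lemma~\ref{l:link}, every vertical annulus in $X^+$ can be homotoped off $L$. But every essential curve of $F$ has positive translation length on the tree dual to some vertical annulus. So $L=\emptyset$ by Lemma~\ref{l:tree}, and $X=X^+$ is a union of closed pages. By (B2) or (B3), the pair $(M,X)$ is bounded after a homeomorphism of $X$. Thus $e$ simplifies, with $X'=M$.

Now assume that no component of $F$ is a virtual fiber, so that $N$ is hyperbolic. Let $Y_0$ be a component of $Y$ that meets $F$. The tori of $\bd Y_0$ are parallel to $\bd N$, and $F\cap Y_0$ is bounded up to isotopy by (B2). So $Y_0$ has a bounded triangulation. For each component $F_0$ of $F\cap Y_0$, with this triangulation, we find by search a retraction $r\colon\Gamma_1\to B$ as above.

Let $g$ be a loop of bounded length in $\Lambda_0\cap F_0$. By Lemma~\ref{l:hom}, it is conjugate in $G$ to a bounded element. So a bounded power of $g$ lies in $B$ and is conjugate \emph{in $\Gamma_1$} to a bounded element. Applying $r$ shows that this power, and hence $g$, has a bounded conjugacy class in $\pi_1F_0$.

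The graph $\Lambda_0$ cuts $F_0$ into disks, so these classes determine it up to isotopy. Hence it is bounded in the triangulation of $Y_0$. It is twist-bounded in $X$, so the gluing of $Y_0$ to $X$ along $F\cap Y_0$ is twist-bounded.

Let $A$ be $Y_0$ with a collar of its boundary tori removed. Adding $A$ to $X$ lowers $\kappa$, and $e$ simplifies by Lemma~\ref{l:drill}. Together with Proposition~\ref{p:tori}, this proves Theorem~\ref{t:simplify}, and therefore Theorem~\ref{t:bound}.\qed

\section{Ambient manifolds with boundary}\label{s:boundary}

Let $M$ be connected with $\bd M\ne\emptyset$. We construct a closed manifold $\widehat M=M\cup W$ in which $W$ can sit in essentially only one way.

A boundary connected sum of $M$ with a handlebody contains $M$ and embeds in $M$. So we may assume that every component $F$ of $\bd M$ is compressible and has genus at least $2$.

Choose a pants decomposition $\PP$ of $\bd M$ in which every curve meets every compressing disk of its boundary component. One exists because the curve complex contains points arbitrarily far from the disk set \cite{Hem}. An essential annulus, or an incompressible annulus that is not boundary parallel, in an irreducible manifold can be made disjoint from some compressing disk of any compressible boundary component. So no prime summand of $M$ contains an incompressible annulus with boundary parallel to curves of $\PP$, except boundary parallel ones.

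For each $F$ choose an irreducible manifold $W_F$ with incompressible boundary $F\sqcup T^2$ and no essential surface with $\chi\ge-1$ other than boundary parallel tori. A Heegaard splitting of large distance gives one \cite{Hem,Scha}. Both choices can be made by search, since the required properties are decidable by normal surface theory.

Glue the manifolds $W_F$ to $M$ and drill out $\PP$. Call the result $M_1$. The pants of $\bd M\setminus\PP$ are incompressible in $M_1$. Cutting an annulus along them shows that no prime summand of $M_1$ has an essential annulus. So the boundary tori of $M_1$ are cusps of hyperbolic JSJ pieces.

Choose two non-homeomorphic one-cusped hyperbolic manifolds $E$ and $E'$. We require that neither is a JSJ piece of a summand of $M_1$, and that the rank of $H_1(\,\cdot\,;\mathbb Z/2)$ of each exceeds that of $M$ by at least $2$. Glue a copy of $E$ to each torus that comes from $\PP$, matching its homological longitude with the boundary slope of the pants. Glue a copy of $E'$ to each remaining torus. This gives $\widehat M$. Let $W$ be the union of the $W_F$ and the copies of $E$ and $E'$, so that the complement of $W$ is $M$.

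\begin{lemma}\label{l:rigid}
The complement of every embedding $j\colon W\to\widehat M$ is homeomorphic to $M$.
\end{lemma}

\begin{proof}
No Dehn filling of $E$ or $E'$ is a connected summand of $\widehat M$. Its homology is too large for a sum of closed summands of $M$. Every other prime summand of $\widehat M$ has both $E$ and $E'$ among its JSJ pieces, so its simplicial volume is too large. Hence $j$ maps the boundary tori of all copies of $E$ and $E'$ to incompressible tori.

The images of the pants are then incompressible as well. So $j(W)$ is disjoint from a system of spheres giving the prime decomposition. By the uniqueness of that decomposition, it suffices to treat the case of irreducible $\widehat M$.

By the uniqueness of the JSJ decomposition, after an isotopy $j$ permutes the copies of $E'$, and it permutes the copies of $E$ preserving their longitudes. Both the pants and their images are therefore thrice-punctured spheres in hyperbolic pieces of $M_1$, so they are totally geodesic \cite{Ada}. Two of them could intersect only in geodesics running out to cusps. Their slopes are parallel in every cusp, so any two are disjoint or equal.

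Each $W_F$ shares its copy of $E'$ with some $j(W_{F'})$. Neither of these two manifolds contains an essential pair of pants, so no boundary pants of one lies in the interior of the other. Hence they coincide. Thus $j(W)$ is isotopic to $W$.
\end{proof}

By Lemma~\ref{l:rigid}, $X$ embeds in $M$ if and only if $X\sqcup W$ embeds in $\widehat M$, with $W$ carrying its given orientation. The latter is decidable by Theorem~\ref{t:bound}. This completes the proof of Theorems~\ref{t:manifold} and~\ref{t:complex}.

\begin{thebibliography}{99}\small
\bibitem{Ada} C. Adams. Thrice-punctured spheres in hyperbolic 3-manifolds. \emph{Trans. Amer. Math. Soc.} 287 (1985).
\bibitem{Agol} I. Agol. The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning). \emph{Doc. Math.} 18 (2013).
\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton. \emph{3-Manifold Groups}. EMS, 2015.
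\bibitem{BD} G. Belletti and R. Detcherry. Embeddability between 3-manifolds is not stable. arXiv:2604.22387.
\bibitem{Bon} F. Bonahon. Geometric structures on 3-manifolds. In \emph{Handbook of Geometric Topology}, North-Holland, 2002.
\bibitem{Bow} B. Bowditch. Bilipschitz triangulations of riemannian manifolds. Preprint, University of Warwick.
\bibitem{BW} G. Bredon and J. Wood. Non-orientable surfaces in orientable 3-manifolds. \emph{Invent. Math.} 7 (1969).
\bibitem{BF} E. Breuillard and K. Fujiwara. On the joint spectral radius for isometries of non-positively curved spaces and uniform growth. \emph{Ann. Inst. Fourier} 71 (2021); arXiv:1804.00748.
\bibitem{Fro} C. Frohman. One-sided incompressible surfaces in Seifert fibered spaces. \emph{Topology Appl.} 23 (1986).
\bibitem{Hag} F. Haglund. Isometries of CAT(0) cube complexes are semi-simple. \emph{Ann. Math. Qu\'ebec} 47 (2023).
\bibitem{HS} J. Hass and P. Scott. The existence of least area surfaces in 3-manifolds. \emph{Trans. Amer. Math. Soc.} 310 (1988).
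\bibitem{Hem} J. Hempel. 3-manifolds as viewed from the curve complex. \emph{Topology} 40 (2001).
\bibitem{JS} W. Jaco and E. Sedgwick. Decision problems in the space of Dehn fillings. \emph{Topology} 42 (2003).
\bibitem{Joh} K. Johannson. \emph{Homotopy Equivalences of 3-Manifolds with Boundaries}. Lecture Notes in Math. 761, Springer, 1979.
\bibitem{Kup} G. Kuperberg. Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization. \emph{Pacific J. Math.} 301 (2019).
\bibitem{Lac} M. Lackenby. Attaching handlebodies to 3-manifolds. \emph{Geom. Topol.} 6 (2002), 889--904.
\bibitem{MSTW} J. Matou\v{s}ek, E. Sedgwick, M. Tancer and U. Wagner. Embeddability in the 3-sphere is decidable. \emph{J. ACM} 65 (2018); arXiv:1402.0815.
\bibitem{Mat} S. Matveev. \emph{Algorithmic Topology and Classification of 3-Manifolds}. Second edition, Springer, 2007.
\bibitem{MSY} W. Meeks, L. Simon and S.-T. Yau. Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature. \emph{Ann. of Math.} 116 (1982).
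\bibitem{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer. Embeddability in $\mathbb R^3$ is NP-hard. \emph{J. ACM} 67 (2020); arXiv:1708.07734.
\bibitem{Neu} L. Neuwirth. An algorithm for the construction of 3-manifolds from 2-complexes. \emph{Proc. Cambridge Philos. Soc.} 64 (1968).
\bibitem{Ran} R. Rannard. Incompressible surfaces in Seifert fibered spaces. \emph{Topology Appl.} 72 (1996).
\bibitem{Scha} M. Scharlemann. Proximity in the curve complex: boundary reduction and bicompressible surfaces. \emph{Pacific J. Math.} 228 (2006).
\bibitem{Sch} M. Schmalian. An algorithm for finding minimal volume hyperbolic links and the Dehn parental test. arXiv:2503.05671.
\bibitem{Wise} D. Wise. \emph{The Structure of Groups with a Quasiconvex Hierarchy}. Ann. of Math. Studies 209, Princeton, 2021.
\end{thebibliography}
\end{document}
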